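# Wave operators for scaling-critical potentials of optimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-\Delta)^m+V$ on $\mathbb R^n$, $n>2m$. For large potentials in a scale-invariant class, we show that the wave operators are integrable superpositions of Euclidean isometries cut off to half-spaces. In particular they are bounded on $L^q$ for all $1\le q\le\infty$. For $m=1$ the class requires exactly $(n-3)/2$ derivatives in $L^2$, which is optimal, and it allows decay $|x|^{-2-\varepsilon}$. Embedded eigenvalues are allowed. The only spectral hypothesis is that the zero-energy states are integrable, and for $m=1$ this is also necessary. When zero is regular, we deduce that the fundamental solution satisfies the free pointwise bound, in odd and even dimensions.

## 1. Introduction

Throughout, $m\ge1$, $n>2m$, $H_0=(-\Delta)^m$, $H=H_0+V$, and
$$s_*=\frac{n+1}{2}-2m .$$

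Cheng, Huang, Huang and Zheng [CHHZ1] asked whether the kernel $K$ of $e^{-itH}P_{ac}$ satisfies the free bound
$$|K(t,x,y)|\lesssim |t|^{-\frac n{2m}}\big(1+|t|^{-\frac1{2m}}|x-y|\big)^{-\frac{n(m-1)}{2m-1}}. \tag{1.1}$$
The underlying question is which potentials preserve all the Lebesgue-space estimates of $H_0$. Since $f(H)P_{ac}=W_\pm f(H_0)W_\pm^*$, this leads to the $L^q$ boundedness of the wave operators
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}.$$

### 1.1. Previous results

**Regularity.** For $m=1$, Yajima [Y1, Y2] proved boundedness for $1\le q\le\infty$ when zero energy is regular. For large potentials in dimensions $n\ge4$, the standard hypotheses remain (see [CMY])
$$|V|\lesssim\langle x\rangle^{-n-2-\varepsilon},\qquad \mathcal F(\langle x\rangle^{2\sigma}V)\in L^{\frac{n-1}{n-2}},\quad \sigma>\tfrac{n-2}{n-1}.$$
Erdoğan and Green [EG2, EG3] treated $m\ge2$. They assumed that there are no embedded eigenvalues, and noted that the effect of such eigenvalues was unknown.

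For $n>4m-1$, these theorems require more than $\frac{n}{n-1}s_*$ derivatives in the Sobolev scale. Erdoğan, Goldberg and Green [EGG1], building on Goldberg and Visan [GV], showed that fewer than $s_*$ derivatives do not suffice. They expected that the sufficient condition was not sharp.

**Decay.** For $m=1$ and $n=3$, Beceanu [B] stated a structure formula for $W_\pm$ in the scale-invariant class
$$\dot B^{1/2}=\Big\{V:\ \sum_{j\in\mathbb Z}2^{j/2}\|V\|_{L^2(|x|\sim2^j)}<\infty\Big\}.$$
Beceanu and Schlag [BS1] reported inaccuracies in that paper and proved a corrected formula for $\langle x\rangle^{1+\varepsilon}V\in L^2$. In [BS2] they treated small potentials in a different scale-invariant norm. The scale-invariant problem for large potentials was left open [S].

**Zero energy.** For rapidly decaying $V$, sufficient moment conditions on the zero eigenfunctions are given in [EGL]. For $m=1$ the exact conditions were found in [CMY].

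**Dispersive estimates.** The bound (1.1) was proved in [CHHZ1, CHHZ2] for odd $n$ and rapidly decaying $V$, with zero regular and no embedded eigenvalues. For $n>4m$ it is assumed there that $V\in C^{s_*}$, which extends [EG1]. For $m=1$ and $n=4$, regularity $C^{1/2+\varepsilon}$ suffices [CCV]. For large scaling-critical potentials, the $L^1\to L^\infty$ estimate was known when $2m<n<4m$ [BG, EGG2].

### 1.2. Results

Fix an exponent $s$ as follows:
$$s=s_*=\tfrac{n-3}2\ \text{ if } m=1;\qquad s\ge0\ \text{ and }\ s_*<s<\tfrac{n-1}2\ \text{ if } m\ge2 .$$
An *atom* is a function $R^{-2m}a((x-x_0)/R)$, where $R>0$, $x_0\in\mathbb R^n$, $a$ is supported in the unit ball, and $\|a\|_{H^s}\le1$. Let $\mathcal B$ be the space of sums $V=\sum c_jV_j$ of atoms, with norm $\inf\sum|c_j|$. It is invariant under translations and under the scaling $V\mapsto\lambda^{2m}V(\lambda\,\cdot)$.

A dyadic partition of unity shows that $V\in\mathcal B$ in each of the following cases:

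- $m=1$ and $\langle x\rangle^{1/2+\varepsilon}V\in H^{(n-3)/2}$;
- $m=1$, $n=3$ and $V\in\dot B^{1/2}$;
- $|\partial^\alpha V|\lesssim\langle x\rangle^{-2m-|\alpha|-\varepsilon}$ for $|\alpha|\le\lceil s\rceil$.

A *half-space* is a set $\Pi=\{x:\omega\cdot x<\tau\}$ with $\omega\in S^{n-1}$ and $\tau\in(-\infty,+\infty]$, so $\mathbb R^n$ is included. Let $\mathcal A$ be the space of operators
$$Bf(x)=\int 1_\Pi(x)\,f(\gamma x)\,d\mu(\Pi,\gamma), \tag{1.2}$$
where $\gamma$ ranges over the isometries of $\mathbb R^n$ and $\mu$ is a finite complex measure. The norm $\|B\|_{\mathcal A}$ is the infimum of the total variation of $\mu$. Both $B$ and $B^*$ are bounded on every $L^q$, $1\le q\le\infty$, with norm at most $\|B\|_{\mathcal A}$.

A *zero-energy state* is a distributional solution $u\in L^{2n/(n-2m)}$ of $(H_0+V)u=0$. This includes both resonances and eigenfunctions. Zero is *regular* if $u=0$ is the only such state. We use the weaker condition

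> **(Z)** Every zero-energy state belongs to $L^1$.

Fix a radial $\chi\in C_c^\infty$ with $\chi=1$ on $|\xi|\le1$ and $\chi=0$ on $|\xi|\ge2$. Put $\chi_\Lambda=\chi(\cdot/\Lambda)$ and $D=-i\nabla$.

**Theorem 1.** *Let $V\in\mathcal B$ be real. The wave operators exist and are complete, and the following hold.*

*(a) $W_\pm(1-\chi_\Lambda(D))\in\mathcal A$ for every $\Lambda>0$.*

*(b) If (Z) holds, then $W_\pm\in\mathcal A$. In particular, $W_\pm$ and $W_\pm^*$ are bounded on $L^q$ for all $1\le q\le\infty$.*

*(c) Suppose $H$ has finitely many positive eigenvalues. If $W_+$ or $W_-$ is bounded on both $L^1$ and $L^\infty$, then (Z) holds.*

For $m=1$ there are no positive eigenvalues [IJ], so (Z) is necessary and sufficient.

**Theorem 2.** *Let $V\in\mathcal B$ be real and satisfy (Z). For all bounded Borel functions $f$ and all $1\le q_1,q_2\le\infty$,*
$$\|f(H)P_{ac}\|_{L^{q_1}\to L^{q_2}}\simeq\|f(H_0)\|_{L^{q_1}\to L^{q_2}} .$$
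*In particular $\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2m}$. If zero is regular, then (1.1) holds.*

**Sharpness.** For $0\le\alpha<s_*$, [EGG1] constructs compactly supported $C^\alpha$ potentials for which boundedness fails at high energy. So the threshold $s_*$ cannot be lowered when it is positive. For $m=1$, Section 6 shows that the decay $|x|^{-2-\varepsilon}$ cannot be relaxed to $|x|^{-2}/\log|x|$.

**Scope.** We do not treat $n\le2m$, or the endpoint $s=s_*$ when $m\ge2$. Thus Theorem 2 does not contain the endpoint regularity of [CHHZ2] for $m\ge2$. Also, (1.2) uses all isometries, whereas the formula of [BS1] uses one reflection and a translation.

### 1.3. Method

Yajima showed that the first Born term is a superposition of reflections cut off to half-spaces. Erdoğan and Green [EG2] extended his calculation to $m\ge2$. We add two observations.

1. Isometries commute with $H_0$. Iterating the Born series therefore only requires the *first* Born term of $V1_\Pi$, uniformly in $\Pi$. The cutoffs do not accumulate.
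2. The function $V1_\Pi$ is rough, but it keeps all derivatives of $V$ tangent to $\partial\Pi$. These derivatives suffice.

Large potentials are then handled by Wiener's lemma. The use of Wiener's theorem in this subject comes from [B, BG, BS1]. Here a finite-rank reduction lets us use the classical scalar lemma.

## 2. Preliminaries

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $\langle f,h\rangle=\int f\bar h$. The Schwartz space is $\mathscr S$, and $\mathcal M$ is the algebra of Fourier transforms of finite measures. Set
$$p=\frac{2n}{n+2m},\qquad p'=\frac{2n}{n-2m}.$$
Then $H^m\subset L^{p'}$ and $L^p\subset H^{-m}$. Since $W_-f=\overline{W_+\bar f}$, we consider only $W=W_+$.

### 2.1. The potentials

Since $s\ge s_*$, we have $H^s\subset L^q$ for some $q>n/2m$. By Hölder's inequality and scaling,
$$\|V\|_{n/2m}+\sup_x\int|x-y|^{2m-n}|V(y)|\,dy\lesssim\|V\|_{\mathcal B}. \tag{2.1}$$
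In particular $V$ maps $L^{p'}$ to $L^p$. A partition of unity shows that $\mathscr S$ embeds continuously in $\mathcal B$. Mollification shows that $C_c^\infty$ is dense in $\mathcal B$.

For real $V$, we define $H$ as a form sum, with domain $\{u\in H^m:(H_0+V)u\in L^2\}$. If $u\in L^2\cap L^{p'}$ and $(H_0+V)u\in L^2$, then $u\in D(H)$, because $Vu\in H^{-m}$.

The form of $V$ is compact on $\dot H^m$. Hence the spectral subspace of $H$ for $(-\infty,0]$ is finite-dimensional.

### 2.2. Free estimates

The free case of (1.1) is classical [Mi]. With the theorem of Keel and Tao [KT], it gives
$$\|e^{-itH_0}f\|_{L^2_tL^{p'}_x}\lesssim\|f\|_2. \tag{2.2}$$

The resolvent $R_0(z)=(H_0-z)^{-1}$ satisfies
$$\sup_z\|R_0(z)\|_{L^p\to L^{p'}}<\infty. \tag{2.3}$$
For $m=1$ this is proved in [KRS]. For general $m$, scale to $|z|=1$. Sobolev embedding handles everything except $z$ near $1$ and $|\xi|$ near $1$. There one factors $|\xi|^2-z^{1/m}$ out of $|\xi|^{2m}-z$, and uses the case $m=1$ with Young's inequality.

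Moreover, $R_0(z):L^p\to L^{p'}$ extends strongly continuously to the closed upper and lower half-planes. It suffices to check this on functions with $\hat g\in C_c^\infty(\mathbb R^n\setminus0)$. For these, $r\mapsto\int_{S^{n-1}} e^{irx\cdot\omega}\hat g(r\omega)\,d\omega$ is Hölder continuous with values in $L^{p'}$, by stationary phase and $p'>2n/(n-1)$. The Plemelj–Privalov theorem then applies.

Let $v=|V|^{1/2}$, $w=v\operatorname{sgn}V$ and $Q(z)=wR_0(z)v$. The operators $Q(z)$ are compact on $L^2$, are norm continuous on each closed half-plane, and tend to $0$ as $|z|\to\infty$. These facts are classical for $v,w\in C_c^\infty$, and follow in general from (2.3) by density.

For real $E$ put
$$\mathcal N(E)=\{u\in L^{p'}:u+R_0(E-i0)Vu=0\}.$$
The map $u\mapsto wu$ identifies $\mathcal N(E)$ with $\ker(I+Q(E-i0))$. The space $\mathcal N(0)$ consists exactly of the zero-energy states.

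### 2.3. Nonzero energies

**Lemma 3.** *Let $V\in\mathcal B$ be real and $E\neq0$. Then $\mathcal N(E)=\ker(H-E)$. For every $\nu\ge0$ and $u\in\mathcal N(E)$,*
$$\|\langle x\rangle^{2\nu}u\|_{p'}\le C_\nu\|u\|_{p'},$$
*locally uniformly in $E\neq0$. In particular $\mathcal N(E)\subset L^1$.*

*Proof.* We use Theorems 1.1 and 1.2 of Ionescu and Schlag [IS], in the following form. Let
$$p_n=\frac{2(n+1)}{n+3},\qquad \rho(x)=\Big(\frac{1+|x|^2}{1+\epsilon|x|^2}\Big)^{\nu},\quad 0<\epsilon\le1.$$
If $g\in L^{p_n}$ and $u_1=(-\Delta-\lambda^2+i0)^{-1}g$, then the averages $R^{-1}\int_{|x|\le R}|u_1|^2$, $R\ge1$, are $O(\|g\|_{p_n}^2)$. If they tend to zero as $R\to\infty$, then
$$\|\rho u_1\|_{p_n'}\lesssim\|\rho g\|_{p_n}, \tag{2.4}$$
uniformly in $\epsilon$ and locally uniformly in $\lambda>0$.

For Schwartz $g$, the averages converge to a constant times $\|\hat g\|^2_{L^2(|\xi|=\lambda)}$. By density and the Stein–Tomas theorem, the same holds for $g\in L^{p_n}$. So (2.4) holds whenever $\hat g$ vanishes on that sphere.

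Let $E=\lambda^{2m}>0$ and $u\in\mathcal N(E)$. The number $\langle R_0(E-i0)Vu,Vu\rangle=-\langle u,Vu\rangle$ is real. Its imaginary part is a nonzero multiple of $\|\widehat{Vu}\|^2_{L^2(|\xi|=\lambda)}$, so $\widehat{Vu}$ vanishes on the sphere. Here we used $p\le p_n$.

Take $\zeta\in C_c^\infty$ equal to $1$ near the sphere. Then $\zeta(D)u=(-\Delta-\lambda^2+i0)^{-1}g$, where
$$\hat g=-\zeta(\xi)\frac{|\xi|^2-\lambda^2}{|\xi|^{2m}-\lambda^{2m}}\widehat{Vu}.$$
We have $\rho(x)\lesssim\rho(y)\langle x-y\rangle^{2\nu}$ uniformly in $\epsilon$. Hence Young's inequality and (2.4) give
$$\|\rho\,\zeta(D)u\|_{p'}\lesssim\|\rho\,\zeta(D)u\|_{p_n'}\lesssim\|\rho g\|_{p_n}\lesssim\|\rho Vu\|_p .$$

The kernel of $(1-\zeta(D))R_0(E-i0)$ is $O(|x|^{2m-n})$ and decays rapidly. The Hardy–Littlewood–Sobolev inequality therefore gives the same bound for $(1-\zeta(D))u$. For $E<0$, this last step applies with $\zeta=0$. In both cases,
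$$\|\rho u\|_{p'}\le C\|\rho Vu\|_p\le C_R\|u\|_{p'}+C\|V1_{|x|>R}\|_{n/2m}\|\rho u\|_{p'}.$$
Choose $R$ large, absorb the last term, and let $\epsilon\to0$. This proves the estimate, and shows that $u\in\ker(H-E)$.

Conversely, an eigenfunction satisfies $u=-R_0(E-i\epsilon)Vu+i\epsilon R_0(E-i\epsilon)u$. The last term tends to $0$ in $L^2$, so $u\in\mathcal N(E)$. ∎

Thus $\{E:\mathcal N(E)\ne0\}$ is closed and countable. Near any compact interval disjoint from this set,
$$v(H-z)^{-1}v=vR_0(z)v\,(I+Q(z))^{-1}$$
is uniformly bounded. The Kato–Lavine theory of locally smooth perturbations [RS, §XIII.7] now gives existence and completeness of $W_\pm$, and absence of singular continuous spectrum. In particular,
$$W^*W=I,\qquad WW^*=P_{ac}=I-P_{pp}.$$

### 2.4. The space $\mathcal A$ and the equation for $W$

Write $U_\gamma f=f\circ\gamma$. For $f,h\in L^2$, the function $(\Pi,\gamma)\mapsto\langle1_\Pi U_\gamma f,h\rangle$ is continuous and vanishes at infinity on $S^{n-1}\times(-\infty,\infty]\times\operatorname{Isom}(\mathbb R^n)$. So $\mathcal A$ is a Banach space, and by Banach–Alaoglu its closed balls are compact in the weak operator topology.

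Consequently, weak limits preserve bounds in $\mathcal A$. By Hahn–Banach, weak integrals obey the triangle inequality in $\mathcal A$. We use both facts freely.

The norm of $\mathcal A$ is unchanged by composition with any $U_\gamma$ on either side, and by conjugation with dilations. In particular,
$$\|b(D)B\|_{\mathcal A},\ \|Bb(D)\|_{\mathcal A}\le\|b\|_{\mathcal M}\|B\|_{\mathcal A}.$$

For a bounded operator $A:L^{p'}\to L^p$, define Friedrichs' operation
$$\langle\Gamma(A)f,h\rangle=i\int_0^\infty\langle Ae^{-itH_0}f,e^{-itH_0}h\rangle\,dt,$$
and put $T_AB=\Gamma(AB)$ for $B\in\mathcal A$. By (2.2), $\|\Gamma(A)\|_{L^2\to L^2}\lesssim\|A\|_{L^{p'}\to L^p}$.

If $U=U_\gamma$, or $U=b(D)$ with $b\in\mathcal M$, then $U$ commutes with $H_0$. Hence $\Gamma(AU)=\Gamma(A)U$ and $\Gamma(UA)=U\Gamma(A)$. For $B$ as in (1.2) and radial $b\in\mathcal M$, Fubini's theorem gives
$$(T_AB)\,b(D)=\int\Gamma(A1_\Pi)\,b(D)\,U_\gamma\,d\mu(\Pi,\gamma). \tag{2.5}$$

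**Lemma 4.** *Let $V\in\mathcal B$ be real and $b\in\mathcal M$. If $B\in\mathcal A$ satisfies $B=b(D)+T_VB$, then $B=Wb(D)$.*

*Proof.* For $f\in\mathscr S$, the equation gives, in the weak sense,
$$Be^{-itH_0}f=e^{-itH_0}b(D)f+i\int_t^\infty e^{-i(t-t')H_0}VBe^{-it'H_0}f\,dt'.$$
Test against a Schwartz function and differentiate at $t=0$. This yields $BH_0f=(H_0+V)Bf$.

Since $Bf\in L^2\cap L^{p'}$, we get $Bf\in D(H)$. As $e^{-itH_0}$ preserves $\mathscr S$, it follows that $e^{itH}Be^{-itH_0}f=Bf$. By (2.2), the integral above tends to $0$ in $L^2$ as $t\to\infty$. Hence $Bf=\lim e^{itH}e^{-itH_0}b(D)f$. ∎

## 3. The half-space estimate

Let $\mathscr S_0=\{F:\hat F\in C_c^\infty(\mathbb R^n\setminus0)\}$. For $F\in\mathscr S_0$, define
$$\ell_F(\omega,\tau)=\int_0^\infty e^{ir\tau}r^{n-2}\hat F(r\omega)\,dr,\qquad(\omega,\tau)\in S^{n-1}\times\mathbb R .$$
The next lemma is the calculation of [Y1] and [EG2], in the form we need.

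**Lemma 5.** *Let $F\in\mathscr S_0$.*

*(i) If $m=1$, then $\|\Gamma(F)\|_{\mathcal A}\lesssim\|\ell_F\|_{L^1}$.*

*(ii) If $m\ge2$ and $\hat F$ is supported in $M/2\le|k|\le2M$, then $\|\Gamma(F)\|_{\mathcal A}\lesssim M^{2-2m}\|\ell_F\|_{L^1}$. Moreover, $\|\Gamma(F)(1-\chi_\Lambda(D))\|_{\mathcal A}\to0$ as $\Lambda\to\infty$.*

*Proof.* For $\hat f,\hat h\in C_c^\infty$,
$$\langle\Gamma(F)f,h\rangle=\frac{i}{(2\pi)^{2n}}\int_0^\infty\!\!\iint e^{it(|\eta+k|^{2m}-|\eta|^{2m})}\hat F(k)\hat f(\eta)\overline{\hat h(\eta+k)}\,d\eta\,dk\,dt .$$
With $k=r\omega$,
$$|\eta+k|^{2m}-|\eta|^{2m}=r(r+2\omega\cdot\eta)P(\eta,k),\qquad P=\sum_{j=0}^{m-1}|\eta+k|^{2j}|\eta|^{2(m-1-j)}>0 .$$
As distributions in $\eta$,
$$\int_0^\infty e^{itr(r+2\omega\cdot\eta)P}\,dt=\frac{i}{rP\,(r+2\omega\cdot\eta+i0)}=\frac1{rP}\int_0^\infty e^{i\sigma(r+2\omega\cdot\eta)}\,d\sigma .$$
Both phases have nonvanishing $\eta$-gradient. The $\eta$-integrals therefore decay rapidly in $t$ and $\sigma$, uniformly for $k\in\operatorname{supp}\hat F$, and we may interchange the integrals. We obtain
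$$\Gamma(F)f(x)=\frac{i}{(2\pi)^n}\int_{S^{n-1}}\int_0^\infty\big[L_F(\omega,\sigma+\omega\cdot x,D)f\big](x+2\sigma\omega)\,d\sigma\,d\omega, \tag{3.1}$$
where
$$L_F(\omega,\tau,\eta)=\int_0^\infty e^{ir\tau}\,\frac{r^{n-2}\hat F(r\omega)}{P(\eta,r\omega)}\,dr .$$

Substitute $\tau=\sigma+\omega\cdot x$. The condition $\sigma>0$ becomes $\omega\cdot x<\tau$, and $x+2\sigma\omega$ is the reflection of $x$ in the hyperplane $\{\omega\cdot x=\tau\}$. Therefore, for $b\in\mathcal M$,
$$\|\Gamma(F)b(D)\|_{\mathcal A}\le\iint\|L_F(\omega,\tau,\cdot)\,b\|_{\mathcal M}\,d\tau\,d\omega. \tag{3.2}$$
For $m=1$ we have $L_F=\ell_F$, which proves (i).

Let $m\ge2$. For $1/4\le r\le4$ we have $P(\eta,r\omega)\gtrsim\langle\eta\rangle^{2m-2}$. So $1/P$ and its $r$-derivatives are symbols of order $-2$ in $\eta$, uniformly in $r$ and $\omega$. Cut off smoothly in $r$ and apply Fourier inversion. This gives
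$$\frac1{P(\eta,r\omega)}=\int_{\mathbb R}e^{ir\theta}b_{\omega,\theta}(\eta)\,d\theta,\qquad \tfrac12\le r\le2,$$
where the $b_{\omega,\theta}$ are symbols of order $-2$ with seminorms $O(\langle\theta\rangle^{-2})$. Summing dyadic pieces, we get
$$\|b_{\omega,\theta}\|_{\mathcal M}\lesssim\langle\theta\rangle^{-2},\qquad\|b_{\omega,\theta}(1-\chi_\Lambda)\|_{\mathcal M}\lesssim\Lambda^{-2}\langle\theta\rangle^{-2}\quad(\Lambda\ge1).$$
By homogeneity of $P$,
$$L_F(\omega,\tau,\eta)=M^{2-2m}\int\ell_F(\omega,\tau+\theta/M)\,b_{\omega,\theta}(\eta/M)\,d\theta .$$
Inserting this in (3.2) proves (ii). ∎

The following estimate is the main step.

**Proposition 6.** *For $V\in\mathcal B$,*
$$\sup_\Pi\|\Gamma(V1_\Pi)\|_{\mathcal A}\lesssim\|V\|_{\mathcal B}. \tag{3.3}$$
*Moreover, given $\varepsilon>0$, there is a finite subset of $\mathscr S_0$ with the following property: for every $\Pi$, some $F$ in this subset satisfies $\|\Gamma(V1_\Pi)-\Gamma(F)\|_{\mathcal A}<\varepsilon$.*

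*Proof.* Conjugation by $f\mapsto f((\cdot-x_0)/R)$ takes $\Gamma(a)$ to $\Gamma(R^{-2m}a((\cdot-x_0)/R))$. For (3.3) it therefore suffices to treat $F=a1_\Pi$, with $a$ supported in the unit ball.

Let $0\le s'<\frac{n-1}2$, and put $\Phi=|\hat F|+|\nabla\hat F|$. Write $k_\perp$ for the component of $k$ parallel to $\partial\Pi$; if $\Pi=\mathbb R^n$, use any hyperplane. Multiplication by $1_\Pi$ commutes with $|D_\perp|^{s'}$. Applying this to $a$ and to the functions $x_ja$ gives
$$\big\||k_\perp|^{s'}\Phi\big\|_2\lesssim\|a\|_{H^{s'}}. \tag{3.4}$$
Also $\|\Phi\|_\infty\lesssim\|a\|_2$.

For dyadic $M$, let $F_M=(\chi_M-\chi_{M/2})(D)F\in\mathscr S_0$. We estimate $\ell_{F_M}$ using the one-dimensional inequality $\|\hat h\|_1\lesssim\|h\|_2^{1/2}\|h'\|_2^{1/2}$. For $M\le1$, it gives $\|\ell_{F_M}\|_{L^1}\lesssim M^{n-2}\|a\|_2$.

For $1\le M\le M'$, let $\tilde F=F_M+F_{2M}+\dots+F_{M'}$. The same inequality, followed by Cauchy–Schwarz on the sphere, gives
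$$\begin{aligned}
\|\ell_{\tilde F}\|_{L^1}&\lesssim\int_{S^{n-1}}\Big(\int_{M/2}^{2M'}r^{2n-4}\Phi(r\omega)^2\,dr\Big)^{1/2}d\omega\\
&\le\Big(\int_{S^{n-1}}\frac{d\omega}{|\omega_\perp|^{2s'}}\Big)^{1/2}\Big(\int_{M/2\le|k|\le2M'}|k|^{n-3-2s'}|k_\perp|^{2s'}\Phi(k)^2\,dk\Big)^{1/2}.
\end{aligned}\tag{3.5}$$
The first factor is finite because $2s'<n-1$. Taking $M'=M$, and using (3.4) and Lemma 5, we obtain
$$\|\Gamma(F_M)\|_{\mathcal A}\lesssim\begin{cases}M^{n-2m}\|a\|_2,&M\le1,\\ M^{s_*-s'}\|a\|_{H^{s'}},&M\ge1.\end{cases}\tag{3.6}$$

Let $F^{(J)}=\sum_{2^{-J}\le M\le2^J}F_M$. We claim that $\|\Gamma(F^{(J)})\|_{\mathcal A}\lesssim\|a\|_{H^s}$, uniformly in $J$ and $\Pi$.

- If $m\ge2$, sum (3.6) with $s'=s>s_*$.
- If $m=1$, sum (3.6) over $M<1$. Treat all $M\ge1$ at once by (3.5), with $s'=\frac{n-3}2$. The factor $|k|^{n-3-2s'}$ is then $1$.

Since $F^{(J)}\to F$ in $L^{n/2m}$, the operators $\Gamma(F^{(J)})$ converge to $\Gamma(F)$ on $L^2$. This proves (3.3).

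For the last assertion, density, (3.3) and scaling let us assume that $V=a$ is smooth and supported in the unit ball. By (3.6) with some $s'>s_*$, we have $\|\Gamma(F)-\Gamma(F^{(J)})\|_{\mathcal A}\to0$ uniformly in $\Pi$. For fixed $J$, (3.6) with $s'=0$ gives $\|\Gamma(F^{(J)})\|_{\mathcal A}\le C_J\|F\|_2$ for every $F\in L^2$ supported in the unit ball. Finally, the family $\{a1_\Pi\}$ is totally bounded in $L^2$. ∎

By (2.5) and (3.3),
$$\|T_V\|_{\mathcal A\to\mathcal A}\lesssim\|V\|_{\mathcal B}. \tag{3.7}$$
With Lemma 4, this already gives $W=\sum_{j\ge0}T_V^jI\in\mathcal A$ for small $V$.

We also need nonlocal perturbations. Let $\tau_yf=f(\cdot+y)$, and let $y\mapsto V_y$ belong to $L^1(\mathbb R^n;\mathcal B)$. For $A=\int V_y\tau_y\,dy$ we have $T_AB=\int T_{V_y}(\tau_yB)\,dy$. Hence
$$\|T_A\|_{\mathcal A\to\mathcal A}+\|A\|_{L^{p'}\to L^p}\lesssim\int\|V_y\|_{\mathcal B}\,dy. \tag{3.8}$$
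This applies to any operator with kernel $A(x,y)\in\mathscr S(\mathbb R^{2n})$, with $V_y(x)=A(x,x+y)$. The right side is then bounded by a Schwartz seminorm of the kernel.

## 4. High energies

From now on, $V\in\mathcal B$ is real.

**Proposition 7.** *$W(1-\chi_{2\Lambda}(D))\in\mathcal A$ for all sufficiently large $\Lambda$.*

*Proof.* We first show that
$$\sup_\Pi\big\|\Gamma\big(V\Gamma(V1_\Pi)\big)(1-\chi_\Lambda(D))\big\|_{\mathcal A}\to0\qquad(\Lambda\to\infty). \tag{4.1}$$
The norms $\|1-\chi_\Lambda\|_{\mathcal M}$ are bounded. By Proposition 6, (3.7) and density, it therefore suffices to prove
$$\big\|\Gamma\big(V_0\Gamma(F)(1-\chi_\Lambda(D))\big)\big\|_{\mathcal A}\to0$$
for fixed $V_0\in C_c^\infty$ and $F\in\mathscr S_0$. For $m\ge2$, this follows from Lemma 5(ii) and (3.7).

For $m=1$, put $y=2\sigma\omega$ in (3.1). We get $V_0\Gamma(F)=\int V_y\tau_y\,dy$, where
$$V_y(x)=c\,|y|^{1-n}V_0(x)\,\ell_F\Big(\frac y{|y|},\frac{|y|}2+\frac{x\cdot y}{|y|}\Big).$$
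Since $\ell_F$ is Schwartz in $\tau$, we have $\|V_y\|_{\mathcal B}\lesssim|y|^{1-n}\langle y\rangle^{-2}$, which is integrable. Right multiplication by $\chi_\Lambda(D)$ convolves $y\mapsto V_y$ with an approximate identity. These convolutions converge to $V_y$ in $L^1(\mathbb R^n;\mathcal B)$, so (3.8) gives the claim. This proves (4.1).

The subspace $\{B\in\mathcal A:B\chi_\Lambda(D)=0\}$ is closed and invariant under $T_V$. For $B$ in this subspace, represented as in (1.2), formula (2.5) and Fubini's theorem give
$$T_V^2B=\int\Gamma\big(V\Gamma(V1_\Pi)\big)(1-\chi_\Lambda(D))\,U_\gamma\,d\mu .$$
By (4.1), $T_V^2$ has norm at most $1/2$ on the subspace when $\Lambda$ is large. The subspace contains $1-\chi_{2\Lambda}(D)$. So $\sum_{j\ge0}T_V^j(1-\chi_{2\Lambda}(D))$ converges in $\mathcal A$, and Lemma 4 identifies the sum. ∎

## 5. Bounded energies

We use Wiener's lemma in its local form: the reciprocal of a nonvanishing function that is locally in $\mathcal FL^1$ is again locally in $\mathcal FL^1$.

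**Proposition 8.** *Suppose $\mathcal N(|\xi_0|^{2m})\subset L^1$. Then $W\zeta(D)\in\mathcal A$ for every $\zeta\in C_c^\infty$ supported sufficiently near $\xi_0$.*

*Proof.* Fix $\Lambda>|\xi_0|$. Put
$$\mathcal A_\Lambda=\{B\in\mathcal A:B=B\chi_{2\Lambda}(D)\},\qquad R_\xi=R_0(|\xi|^{2m}-i0).$$

**Step 1: finite-rank approximation.** We construct a decomposition
$$V=A+\sum_{j=1}^N\langle\,\cdot\,,\beta_j\rangle\alpha_j,\qquad\alpha_j,\beta_j\in\mathscr S,$$
such that
$$\|T_A\|_{\mathcal A_\Lambda\to\mathcal A_\Lambda}\le\tfrac12,\qquad\sup_{|\xi|\le2\Lambda}\|R_\xi A\|_{L^{p'}\to L^{p'}}\le\tfrac12. \tag{5.1}$$
Take $V_0\in C_c^\infty$ and write
$$V=(V-V_0)+(1-\chi_M(D))V_0+\chi_M(D)V_0 .$$
By (3.7) and (2.3), the first term is small in both norms of (5.1) if $V_0$ is close to $V$ in $\mathcal B$.

The second term is small in both norms if $M$ is large. For the first norm, (2.5) reduces this to the smallness of
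$$\sup_\Pi\|(1-\chi_M(D))\,\Gamma(V_01_\Pi)\,\chi_{2\Lambda}(D)\|_{\mathcal A}.$$
This tends to $0$ by Proposition 6, because $(1-\chi_M(D))F\chi_{2\Lambda}(D)=0$ for each $F\in\mathscr S_0$ once $M$ is large. For the second norm, $V_0$ maps $L^{p'}$ to $L^2$, and $R_\xi(1-\chi_M(D)):L^2\to H^m$ has norm $O(M^{-m})$.

The third term has a Schwartz kernel. Approximate this kernel in $\mathscr S(\mathbb R^{2n})$ by a finite sum $\sum\alpha_j(x)\overline{\beta_j(y)}$. The error is small in both norms, by (3.8) and (2.3). This proves (5.1).

**Step 2: symbols.** Say that an operator $C$ has *symbol* $g$ if $Cf=(2\pi)^{-n}\int g(\xi)\hat f(\xi)\,d\xi$ for $f\in\mathscr S$. Here $g$ is continuous, supported in $|\xi|\le2\Lambda$, and takes values in $L^p$ or in $L^{p'}$.

If $C:L^{p'}\to L^p$ has an $L^p$-valued symbol $g$, then $\Gamma(C)$ has the $L^{p'}$-valued symbol $-R_\xi g(\xi)$. To see this, insert $e^{-\epsilon t}$ in the definition of $\Gamma$, use
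$$i\int_0^\infty e^{-\epsilon t}e^{it(H_0-E)}\,dt=-R_0(E-i\epsilon),$$
and let $\epsilon\to0$.

Let $C_j$ be the operator with symbol $\chi_\Lambda(\xi)\alpha_j$. It has a Schwartz kernel, so $\Gamma(C_j)\in\mathcal A_\Lambda$. Define elements of $\mathcal A_\Lambda$ by
$$B_0=(I-T_A)^{-1}\chi_\Lambda(D),\qquad B_j=(I-T_A)^{-1}\Gamma(C_j)\quad(1\le j\le N).$$
Summing the Neumann series, we find that for $j\ge1$ the operator $B_j$ has symbol
$$u_j(\xi)=-\chi_\Lambda(\xi)(I+R_\xi A)^{-1}R_\xi\alpha_j .$$

For $B\in\mathcal A$ and $\phi\in L^1\cap L^2$, put $[B,\phi]=\overline{\widehat{B^*\phi}}$. This function lies in $\mathcal FL^1$, because $B^*$ is bounded on $L^1$. It is characterized by
$$\langle Bf,\phi\rangle=(2\pi)^{-n}\int[B,\phi]\,\hat f\,d\xi .$$
Hence $[Bb(D),\phi]=b\,[B,\phi]$, and $[B_j,\phi](\xi)=\langle u_j(\xi),\phi\rangle$ for $j\ge1$.

**Step 3: a finite linear system.** Let $G_{ij}=[B_j,\beta_i]$ and $g_i=[B_0,\beta_i]$ for $1\le i,j\le N$. Suppose that $\zeta\in C_c^\infty$ and $c\in(\mathcal FL^1)^N$ are supported in $|\xi|<\Lambda$, and that
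$$(I-G)c=\zeta g .$$
We claim that
$$W\zeta(D)=B_0\zeta(D)+\sum_{j=1}^NB_jc_j(D)\in\mathcal A. \tag{5.2}$$
Call the right side $B$. The linear system says that $[B,\beta_i]=c_i$. Hence $(V-A)B=\sum C_jc_j(D)$, and
$$(I-T_A)B=\zeta(D)+\sum\Gamma(C_j)c_j(D)=\zeta(D)+T_{V-A}B .$$
Lemma 4 now gives (5.2).

Next, suppose $|\xi|<\Lambda$ and $e\in\ker(I-G(\xi))$. The function $u=\sum e_ju_j(\xi)$ satisfies $\langle u,\beta_i\rangle=e_i$. Therefore
$$(I+R_\xi A)u=-R_\xi\sum e_j\alpha_j=-R_\xi(V-A)u .$$
So $e\mapsto u$ is an injection of $\ker(I-G(\xi))$ into $\mathcal N(|\xi|^{2m})$.

Only countably many of the spaces $\mathcal N(E)$ are nonzero. Hence the open set
$$\Omega=\{|\xi|<\Lambda:\det(I-G(\xi))\ne0\}$$
is dense in the ball. Put $\tilde c=(I-G)^{-1}g$ on $\Omega$. By Wiener's lemma, (5.2) holds with $c=\zeta\tilde c$ for every $\zeta\in C_c^\infty(\Omega)$. If $\xi_0\in\Omega$, we are done.

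**Step 4: eigenvalues give removable singularities.** Suppose $\xi_0\notin\Omega$. Let $\phi_1,\dots,\phi_L\in\mathcal N(|\xi_0|^{2m})$ be the images of a basis of $\ker(I-G(\xi_0))$. By hypothesis they lie in $L^1\cap L^{p'}\subset L^2$. So they are eigenfunctions of $H$, and are orthogonal to the range of $W$.

Applying this orthogonality to (5.2), for all $\zeta\in C_c^\infty(\Omega)$, gives
$$\sum_{j=1}^N[B_j,\phi_l]\,\tilde c_j=-[B_0,\phi_l]\quad\text{on }\Omega,\qquad 1\le l\le L.$$
Append these equations to $(I-G)\tilde c=g$. We obtain a rectangular system $\mathbf G\tilde c=\mathbf g$ on $\Omega$, whose coefficients lie in $\mathbb C+\mathcal FL^1$.

The matrix $\mathbf G(\xi_0)$ is injective. Indeed, if $\mathbf G(\xi_0)e=0$, then $u=\sum e_ju_j(\xi_0)$ lies in the span of the $\phi_l$ and is orthogonal to each of them. So $u=0$, and hence $e=0$.

By Wiener's lemma,
$$c'=(\mathbf G^*\mathbf G)^{-1}\mathbf G^*\mathbf g$$
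is locally in $\mathcal FL^1$ on a neighborhood of $\xi_0$. It agrees there with $\tilde c$ on the dense set $\Omega$. By continuity, $(I-G)c'=g$ on the whole neighborhood. Now apply (5.2) with $c=\zeta c'$. ∎

**Proof of Theorem 1(a) and (b).** By Lemma 3, Proposition 8 applies at every $\xi_0\ne0$. Under (Z), it applies at $\xi_0=0$ as well. Combine this with Proposition 7 and a finite partition of unity. ∎

## 6. Necessity

**Proof of Theorem 1(c).** If $W$ is bounded on $L^1$ and $L^\infty$, then $W$, $W^*$ and $P_{pp}=I-WW^*$ are bounded on every $L^q$. By the hypothesis and Section 2, $P_{pp}$ has finite rank. Its range therefore equals $P_{pp}(C_c^\infty)$, which lies in $L^1\cap L^\infty$. By density, $P_{pp}$ maps $L^{p'}$ into the same range.

Let $u\in\mathcal N(0)$. Then $u=-R_0(0)Vu\in\dot H^m$. For $f\in\mathscr S$ we have $Wf\in D(H)$ and $HWf=WH_0f\in L^p$. The form of $H$ is symmetric on $\dot H^m$, so
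$$\langle W^*u,H_0f\rangle=\langle u,HWf\rangle=\langle(H_0+V)u,Wf\rangle=0 .$$
Thus $W^*u$ is a polynomial in $L^{p'}$, and so it vanishes. Therefore $u=P_{pp}u\in L^1$. ∎

**Sharpness of the decay.** Let $m=1$ and
$$V=-\frac{c}{\langle x\rangle^{2}\log(2+|x|^2)},$$
with $c>0$ small. Then $V$ is small in $L^{n/2}$, so $\sup_z\|Q(z)\|<1$. Hence zero is regular and $W$ is unitary.

If $W$ were bounded on $L^1$ and $L^\infty$, then $e^{-tH}=We^{t\Delta}W^*$ would be uniformly bounded on $L^\infty$. But Duhamel's formula and positivity give
$$e^{-tH}1\ge\int_0^te^{t'\Delta}|V|\,dt'.$$
As $t\to\infty$, the right side increases to $(-\Delta)^{-1}|V|\equiv+\infty$. So the conclusion of Theorem 1(b) fails for this smooth potential.

## 7. The fundamental solution

The norm equivalence in Theorem 2 follows from Theorem 1(b) and the identities
$$f(H)P_{ac}=Wf(H_0)W^*,\qquad f(H_0)=W^*f(H)P_{ac}W .$$
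In particular $|K(t,x,y)|\lesssim|t|^{-n/2m}$, which is (1.1) when $m=1$.

Now let $m\ge2$, and let zero be regular. We obtain the spatial decay by combining Theorem 1 with a propagation estimate of Combes–Thomas type.

First, $P_{pp}$ has finite rank. Indeed, $I+Q(E-i0)$ is invertible for $E$ near $0$ and for $E$ large. For $E$ in a compact subset of $(0,\infty)$, the normalized eigenfunctions are bounded in $H^m$ and decay uniformly by Lemma 3. They therefore form a precompact subset of $L^2$, and so span a finite-dimensional space.

**Step 1: uniform bounds after rescaling.** The kernel of $R_0(-N^{2m})$ is $O(|x|^{2m-n}e^{-cN|x|})$. In $L^1+L^{p'}$, it tends to the kernel of $R_0(0)$ as $N\to0$, and to zero as $N\to\infty$.

It follows that, on both $L^{p'}$ and $L^\infty$, the operator $R_0(0)V$ is compact, and $R_0(-N^{2m})V$ tends in norm to $R_0(0)V$ as $N\to0$ and to $0$ as $N\to\infty$. For $V\in C_c^\infty$ this follows from Young's inequality. The general case follows by density, using (2.1) and (2.3).

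By regularity, $I+R_0(0)V$ is injective on $L^{p'}$. It is also injective on $L^\infty$. To see this, write $V=V_0+V_1$ with $V_0\in C_c^\infty$ and $V_1$ small in $\mathcal B$. A bounded null vector satisfies
$$u=-(I+R_0(0)V_1)^{-1}R_0(0)V_0u,$$
and the Neumann series converges in both spaces. So $u\in L^{p'}$, and hence $u=0$.

Let $V_N=N^{-2m}V(\cdot/N)$ and $H_N=H_0+V_N$. This operator is conjugate to $N^{-2m}H$ by a dilation. By the Fredholm alternative, there is $\delta>0$ such that $(I+R_0(-1)V_N)^{-1}$ is bounded on $L^{p'}$ and on $L^\infty$, uniformly for $N\notin(\delta,1/\delta)$. The splitting just used shows that the two inverses agree on $L^{p'}\cap L^\infty$.

We consider only such $N$, and all constants below are uniform in $N$. We also take $\delta$ so small that $H$ has no eigenvalue in $[-2\delta^{2m},2\delta^{2m}]$. Put
$$\mathcal R=(H_N+1)^{-1}=(I+R_0(-1)V_N)^{-1}R_0(-1).$$
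Since $\mathcal R=R_0(-1)(I-V_N\mathcal R)$, this operator is uniformly bounded from $H^{-m}$ to $H^m$.

**Step 2: exponential weights.** For $a\in\mathbb C^n$, write $X_a=e^{a\cdot x}Xe^{-a\cdot x}$. The identities for conjugated operators used below are clear for imaginary $a$. They extend to small complex $a$ by analytic continuation, after testing on $C_c^\infty$.

By the kernel bound and (2.1), $(R_0(-1)V_N)_a-R_0(-1)V_N$ has norm $O(|a|)$ on $L^\infty$. Hence, for $|a|$ small, $\mathcal R_a$ maps $L^q$ to $L^\infty$ whenever $n/2m<q\le\infty$. By duality and interpolation, it maps $L^{q_1}$ to $L^{q_2}$ whenever $0\le1/q_1-1/q_2<2m/n$. So $\mathcal R_a^n$ maps $L^2$ to $L^\infty$. Taking $a$ along the coordinate axes, we find $\kappa>0$ such that
$$\operatorname*{ess\,sup}_x\big\|e^{\kappa|x-\cdot|}\,\mathcal R^n(x,\cdot)\big\|_2\lesssim1. \tag{7.1}$$
With Lemma 3, this also shows that the eigenfunctions of $H$ are bounded and decay rapidly.

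For nonreal $z$ with $|z|\le3$, the identity
$$(H_N-z)^{-1}=\mathcal R+(z+1)\mathcal R^2+(z+1)^2\,\mathcal R(H_N-z)^{-1}\mathcal R$$
shows that $(H_N-z)^{-1}:H^{-m}\to H^m$ has norm $O(|\operatorname{Im}z|^{-1})$. Also, $(H_N)_a-H_N:H^m\to H^{-m}$ has norm $O(|a|)$. After decreasing $\kappa$, a Neumann series gives
$$\|((H_N-z)^{-1})_a\|_{L^2\to L^2}\lesssim|\operatorname{Im}z|^{-1}\qquad\text{for }|a|\le\kappa|\operatorname{Im}z| .$$
Let $d=|x-y|$, and let $X,Y$ be the balls of radius $d/4$ about $x,y$. Taking $a$ along $x-y$, we get
$$\|1_X(H_N-z)^{-1}1_Y\|_{L^2\to L^2}\lesssim|\operatorname{Im}z|^{-1}e^{-\kappa d|\operatorname{Im}z|/2}. \tag{7.2}$$

**Step 3: propagation.** Let $\varphi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Let $\tilde\varphi$ be an almost analytic extension supported in $|z|\le3$, so that $|\bar\partial\tilde\varphi|\lesssim_\nu|\operatorname{Im}z|^\nu$ for all $\nu$. Put $\Psi(E)=e^{-iTE}(E+1)^{2n}\varphi(E)$. The Helffer–Sjöstrand formula reads
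$$\Psi(H_N)=\frac1\pi\int_{\mathbb C}e^{-iTz}(z+1)^{2n}\,\bar\partial\tilde\varphi(z)\,(H_N-z)^{-1}\,d^2z .$$
If $|T|\le\kappa d/4$, then (7.2) gives $\|1_X\Psi(H_N)1_Y\|_{L^2\to L^2}\lesssim_\nu\langle d\rangle^{-\nu}$.

We have $e^{-iTH_N}\varphi(H_N)=\mathcal R^n\Psi(H_N)\mathcal R^n$, and $\Psi(H_N)$ is uniformly bounded on $L^2$. By (7.1), the kernel of this product at $(x,y)$ is therefore $O(\langle d\rangle^{-\nu})$. Take $\nu=n/2$ and undo the scaling. We obtain
$$\big|e^{-itH}\varphi(N^{-2m}H)(x,y)\big|\lesssim(N/d)^{n/2}\qquad\text{if }|t|N^{2m-1}\le\kappa d/4. \tag{7.3}$$

The same bound holds with $P_{ac}$ inserted. If $N\le\delta$, no eigenvalue contributes. If $N\ge1/\delta$, the finitely many eigenfunctions contribute $O(\langle d\rangle^{-n/2})=O((N/d)^{n/2})$.

**Step 4: conclusion.** Given $t\ne0$ and $d=|x-y|>0$, let $N$ be the largest dyadic number outside $(\delta,1/\delta)$ with $|t|N^{2m-1}\le\kappa d/4$. Then $N\simeq(d/|t|)^{1/(2m-1)}$.

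The Hessian of $|\xi|^{2m}$ is nondegenerate away from $0$. By stationary phase, the part of $e^{-itH_0}$ at frequency $M$ has kernel $O(M^n(|t|M^{2m})^{-n/2})$. Since $m\ge2$, these bounds are summable over dyadic $M\gtrsim N$. Theorem 1(b) therefore gives
$$\big\|e^{-itH}(1-\varphi(N^{-2m}H))P_{ac}\big\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}N^{-n(m-1)}\simeq(N/d)^{n/2}.$$
Adding (7.3), with $P_{ac}$ inserted, we get
$$|K(t,x,y)|\lesssim(N/d)^{n/2}\simeq|t|^{-\frac n{2m}}\big(|t|^{-\frac1{2m}}d\big)^{-\frac{n(m-1)}{2m-1}}$$
for almost every $(x,y)$. Together with $|K|\lesssim|t|^{-n/2m}$, this proves (1.1) and completes the proof of Theorem 2. ∎

## References

[B] M. Beceanu, *Structure of wave operators for a scaling-critical class of potentials*, Amer. J. Math. 136 (2014); arXiv:1101.0502.

[BG] M. Beceanu, M. Goldberg, *Schrödinger dispersive estimates for a scaling-critical class of potentials*, Comm. Math. Phys. 314 (2012).

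[BS1] M. Beceanu, W. Schlag, *Structure formulas for wave operators*, Amer. J. Math. 142 (2020); arXiv:1612.07304.

[BS2] M. Beceanu, W. Schlag, *Structure formulas for wave operators under a small scaling invariant condition*, arXiv:1701.03015.

[CCV] F. Cardoso, C. Cuevas, G. Vodev, *Dispersive estimates for the Schrödinger equation in dimensions four and five*, arXiv:0802.1987.

[CHHZ1] H. Cheng, S. Huang, T. Huang, Q. Zheng, *Pointwise estimates for the fundamental solutions of higher order Schrödinger equations in low odd dimensions*, arXiv:2401.04969.

[CHHZ2] H. Cheng, S. Huang, T. Huang, Q. Zheng, *Pointwise estimates for the fundamental solutions of higher order Schrödinger equations in odd dimensions II: high dimensional case*, arXiv:2409.00117.

[CMY] H. Cheng, C. Miao, X. Yao, *Endpoint mapping properties of wave operators for Schrödinger operators in dimensions $n\ge3$*, arXiv:2610.00869.

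[EG1] M. B. Erdoğan, W. R. Green, *Dispersive estimates for the Schrödinger equation for $C^{(n-3)/2}$ potentials in odd dimensions*, Int. Math. Res. Not. (2010).

[EG2] M. B. Erdoğan, W. R. Green, *The $L^p$-continuity of wave operators for higher order Schrödinger operators*, arXiv:2107.09620.

[EG3] M. B. Erdoğan, W. R. Green, *A note on endpoint $L^p$-continuity of wave operators for classical and higher order Schrödinger operators*, arXiv:2207.14264.

[EGG1] M. B. Erdoğan, M. Goldberg, W. R. Green, *Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schrödinger operators*, arXiv:2206.12929.

[EGG2] M. B. Erdoğan, M. Goldberg, W. R. Green, *Dispersive estimates for higher order Schrödinger operators with scaling-critical potentials*, arXiv:2308.11745.

[EGL] M. B. Erdoğan, W. R. Green, K. LaMaster, *$L^p$ boundedness of wave operators for higher order Schrödinger operators with threshold eigenvalues*, arXiv:2506.16378.

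[GV] M. Goldberg, M. Visan, *A counterexample to dispersive estimates for Schrödinger operators in higher dimensions*, Comm. Math. Phys. 266 (2006).

[IJ] A. D. Ionescu, D. Jerison, *On the absence of positive eigenvalues of Schrödinger operators with rough potentials*, Geom. Funct. Anal. 13 (2003).

[IS] A. D. Ionescu, W. Schlag, *Agmon–Kato–Kuroda theorems for a large class of perturbations*, Duke Math. J. 131 (2006); arXiv:math/0409313.

[KRS] C. Kenig, A. Ruiz, C. Sogge, *Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators*, Duke Math. J. 55 (1987).

[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[Mi] A. Miyachi, *On some singular Fourier multipliers*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

[S] W. Schlag, *Structure theorems for intertwining operators*, lecture at the Institute for Advanced Study, November 2017; see also the survey arXiv:1802.01982.

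[Y1] K. Yajima, *The $W^{k,p}$-continuity of wave operators for Schrödinger operators*, J. Math. Soc. Japan 47 (1995).

[Y2] K. Yajima, *The $W^{k,p}$-continuity of wave operators for Schrödinger operators III*, J. Math. Sci. Univ. Tokyo 2 (1995).
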